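\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\renewcommand{\H}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\ee}{\mathbf e}
\newcommand{\sm}{\setminus}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title[The Euclidean distance and the converse]{Dahlberg's theorem in higher co-dimension: the Euclidean distance and the converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

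\begin{abstract}
David, Feneuil and Mayboroda extended Dahlberg's theorem to sets $\Gamma\subset\R^n$ of dimension $d<n-1$ by means of the operators $-\diver D_\alpha^{d+1-n}\nabla$, where $D_\alpha$ is a regularized distance to $\Gamma$. They could use the Euclidean distance only when $d=1$.

We find the exact range of dimensions for the Euclidean distance. If $d\le4$, the harmonic measure is $A^\infty$ on every uniformly rectifiable set. If $d\ge5$, it is singular on a generic periodic $C^1$ graph, and hence on graphs with arbitrarily small Lipschitz constant. We also disprove the conjectured converse. For all $1\le d<n-1$ we construct a purely unrectifiable Ahlfors regular set on which the harmonic measure is $A^\infty$ for the Euclidean distance and for every $D_\alpha$.
\end{abstract}

\maketitle

\noindent{\bf Key words.} Harmonic measure in higher co-dimension, degenerate elliptic operators, Euclidean distance, uniform rectifiability, singular elliptic measure.

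\tableofcontents

\section{Introduction}

\subsection{History and motivation}

By Dahlberg's theorem \cite{Da}, the harmonic measure of a Lipschitz domain is an $A^\infty$ weight with respect to surface measure. In co-dimension one the geometry behind this is now understood. For a uniform domain with Ahlfors regular boundary, the $A^\infty$ property holds exactly when the boundary is uniformly rectifiable \cite{HM,HMU,AHMNT}.

A set $\Gamma\subset\R^n$ of dimension $d<n-1$ is invisible to harmonic functions. David, Feneuil and Mayboroda \cite{DFM1} therefore replaced the Laplacian with operators $-\diver D^{d+1-n}\nabla$, where $D$ is comparable to the distance to $\Gamma$. In \cite{DFM2} they proved the $A^\infty$ property on Lipschitz graphs with small constant, when $D$ is one of the regularized distances $D_\alpha$ recalled below. David and Mayboroda \cite{DM1} and Feneuil \cite{F1} extended this to all uniformly rectifiable sets, and Carleson perturbations of these operators were treated in \cite{MP,FP}. This work leaves two questions open.

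The first concerns the most natural choice, $D=\dist(\cdot,\Gamma)$. The main theorem of \cite{DFM2} covers it only for $d=1$, because the proof uses the numbers $\beta_\infty$ of P.~Jones. The introduction of \cite{DM1} notes that this choice defeats the known argument even on small Lipschitz graphs. We know of no earlier theorem or counterexample for $d\ge2$.

The second is the converse. David, Engelstein and Mayboroda \cite{DEM} found that for the ``magic'' exponent $\alpha=n-d-2>0$ the $A^\infty$ property holds on every Ahlfors regular set. It has been expected that this exponent is the only exception, and that for all others the $A^\infty$ property implies uniform rectifiability; see the introductions of \cite{DM1,DFM3}.

\emph{The purpose of this paper is to answer both questions, for all integers $1\le d<n-1$.}

\subsection{Main results. Harmonic measure and the $A^\infty$ condition}

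Set $m=n-d\ge2$. Let $\Gamma\subset\R^n$ be Ahlfors regular of dimension $d$. This means that $\Gamma$ is the support of a measure $\sigma$ with $\sigma(B(x,r))\approx r^d$ for $x\in\Gamma$ and $r>0$. It is \emph{uniformly rectifiable} if each such ball meets the image of a ball $B(0,r)\subset\R^d$, under a $C$-Lipschitz map, in a set of $\sigma$-measure at least $C^{-1}r^d$. Write $\Omega=\R^n\sm\Gamma$ and $\delta(X)=\dist(X,\Gamma)$, and set
\[
D_\alpha(X)=\Big(\int_\Gamma|X-y|^{-d-\alpha}d\sigma(y)\Big)^{-1/\alpha}\quad(0<\alpha<\infty),\qquad D_\infty=\delta .
\]
These functions are Lipschitz and comparable to $\delta$. We study
\[
L_\alpha=-\diver D_\alpha^{1-m}\nabla,\qquad 0<\alpha\le\infty .
\]

We recall the theory of $L=-\diver w\nabla$ for a measurable weight $w\approx\delta^{1-m}$. The constants, and the exponent $\theta\in(0,1)$, depend only on $n$, $d$ and the constants for $\sigma$ and $w$.

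\smallskip
\noindent{\bf (E1)} \cite[Sections 2, 8, 11]{DFM1}. For $x\in\Gamma$ and $r>0$ there is a corkscrew point $A_{x,r}$, with $|A_{x,r}-x|\le r\lesssim\delta(A_{x,r})$. Two points $X,Y\in\Omega$ are joined by a Harnack chain of length $\lesssim\log(2+|X-Y|/\min(\delta(X),\delta(Y)))$. Solutions satisfy the interior Caccioppoli, Harnack and H\"older estimates.

\smallskip
\noindent{\bf (E2)} \cite[Sections 8, 9]{DFM1}. There are probability measures $\omega^X$ on $\Gamma$ such that, for $g$ bounded and continuous, $X\mapsto\int g\,d\omega^X$ is a solution which extends continuously to $\Gamma$ by $g$. Moreover,
\begin{equation}\label{holder}
\omega^X(\Gamma\sm B(x,r))\le C\big(|X-x|/r\big)^\theta\qquad\text{for }x\in\Gamma,\ r>0 .
\end{equation}
It follows that the \emph{maximum principle} $\sup_Ou=\sup_{\partial O}u$ holds for bounded solutions $u\in C(\overline O)$ in any open set $O\subset\Omega$. For bounded $O$, test the equation with $(u-\lambda)_+$. For unbounded $O$, compare on $O\cap B(x,R)$ with a multiple of the solution whose data, with values in $[0,1]$, is $0$ on $B(x,R/4)$ and $1$ outside $B(x,R/2)$. By \eqref{holder} and Harnack's inequality, this solution is $\gtrsim1$ on $\partial B(x,R)$ and tends to $0$ pointwise as $R\to\infty$.

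\smallskip
\noindent{\bf (E3)} Up to a factor, there is a unique positive solution $G$ in $\Omega$ that vanishes continuously on $\Gamma$. There is a measure $\omega^\infty$ on $\Gamma$ with $\int\phi\,d\omega^\infty=-\int w\nabla G\cdot\nabla\phi$ for $\phi\in C_c^\infty(\R^n)$. For $x\in\Gamma$ and $X\in B(x,r)$,
\begin{equation}\label{green}
\omega^\infty(B(x,r))\approx r^{d-1}G(A_{x,r}),\qquad G(X)\le C\big(|X-x|/r\big)^\theta G(A_{x,r}).
\end{equation}
These facts come from the comparison principle and the Green function estimates of \cite[Section 11]{DFM1}, by sending the pole to infinity. See \cite[Section 6]{DEM} and \cite[Section 2]{F2}.

\smallskip
As in \cite{DFM2}, we say that the harmonic measure is $A^\infty$ if for every $\eps>0$ there is $\eps'>0$ such that, for $x\in\Gamma$, $r>0$, $X=A_{x,r}$ and every Borel set $E\subset\Gamma\cap B(x,r)$,
\[
\omega^X(E)<\eps'\omega^X(B(x,r))\ \Longrightarrow\ \sigma(E)<\eps\,\sigma(B(x,r)).
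\]

\noindent{\bf (E4)} \cite[Theorem 1.22]{FP}; see also \cite{DFM2,F1}. The harmonic measure is $A^\infty$, with quantitative bounds, as soon as every solution with $|u|\le1$ satisfies
\begin{equation}\label{CME}
\int_{B(x,R)}|\nabla u|^2\delta^{2-m}\le CR^d\qquad\text{for }x\in\Gamma,\ R>0 .
\end{equation}

Here are our results for the Euclidean distance.

\begin{theorem}\label{T1}
Let $\Gamma\subset\R^n$ be uniformly rectifiable of dimension $d<n-1$, with $d\le4$. Then the harmonic measure of $L_\infty=-\diver\dist(\cdot,\Gamma)^{d+1-n}\nabla$ is $A^\infty$. The bounds depend only on $n$, $d$ and the constants of Ahlfors regularity and uniform rectifiability.
\end{theorem}

\begin{theorem}\label{T2}
Let $5\le d<n-1$, and let $\X$ be the Banach space of $\Z^d$-periodic $C^1$ maps $\vp:\R^d\to\R^{n-d}$. For all $\vp$ in a dense $G_\delta$ subset of $\X$, the harmonic measure of $L_\infty$ on the graph of $\vp$, with any pole, is singular with respect to $\H^d$.
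\end{theorem}

So for $d\ge5$ the regularization in \cite{DFM2} cannot be avoided, however small the Lipschitz constant is. Our third result concerns the converse.

\begin{theorem}\label{T3}
For all integers $1\le d<n-1$ there is a purely $d$-unrectifiable Ahlfors regular set $\Gamma\subset\R^n$ of dimension $d$ such that, with $\sigma=\H^d_{|\Gamma}$, the harmonic measure of $L_\alpha$ is $A^\infty$ for every $\alpha\in(0,\infty]$.
\end{theorem}

This does not conflict with the characterization of uniform rectifiability by second derivatives of the Green function due to Feneuil and Li \cite{FL}.

\subsection{Main results. A sufficient condition with $L^1$ averages}

Let $\W$ be a decomposition of $\Omega$ into dyadic Whitney cubes $W$, of sidelength $\ell(W)$, such that $\delta\approx\ell(W)$ on $4W$. By Ahlfors regularity, a ball $B(x,R)$ with $x\in\Gamma$ meets at most $C(R/\ell)^d$ cubes of sidelength $\ell$, and only when $\ell\lesssim R$. We call $(e_W)_{W\in\W}$ a \emph{Carleson family} if
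\[
\sum_{W\cap B(x,R)\ne\emptyset}e_W^2\,\ell(W)^d\le CR^d\qquad\text{for }x\in\Gamma,\ R>0 .
\]
Such a family is bounded.

\begin{theorem}\label{T4}
Let $\Gamma$ be Ahlfors regular, and let $w\approx\delta^{1-m}$ satisfy $|\nabla w|\lesssim\delta^{-m}$. Suppose that there are a function $v\in W^{1,2}_{loc}(\Omega)$ and a divergence free vector field $H\in L^2_{loc}(\Omega)$ such that
\[
v\approx\delta,\qquad\fint_W|\nabla v|\lesssim1,\qquad e_W=\fint_W|\nabla v-w^{-1}H|\ \text{ is a Carleson family.}
\]
Then \eqref{CME} holds for $-\diver w\nabla$, and its harmonic measure is $A^\infty$.
\end{theorem}

This is a variant of the criterion of Feneuil \cite{F1}, and we use his integration by parts and his choice of $H$. The difference is that the error is measured by $L^1$ averages, which we need when $d=4$.

\subsection{Spikes and necklaces}

Here is a heuristic reason for the threshold. A spike of height and width $h$ on a plane has measure about $h^d$. Seen from distance $1$, it changes $\delta$ by about $h$ above a disc of radius $\sqrt h$. Spikes at mutual distance $\sqrt h$ thus perturb the coefficient by $h$ in a whole Whitney region, while they occupy a proportion $h^{d/2}$ of the boundary. About $h^{-2}$ such perturbations, at different scales, destroy absolute continuity. This is the Riesz product mechanism behind the counterexamples of \cite{CFK,MM,FKP}. There is room for that many generations of spikes only if $d/2>2$.

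Theorem \ref{T3} rests on a symmetry. Replace a line of $\R^3$ by a row of unit circles around it, at mutual distance $2\pi$. Length is preserved, and isometries act transitively on the new set, so its harmonic measure with pole at infinity is a multiple of length. We iterate this at widely separated scales and get an unlinked relative of Antoine's necklace. The closest earlier examples are the planar Cantor sets of dimension less than $1$ with $\omega\approx\H^s$ for the Laplacian, due to David, Jeznach and Julia \cite{DJJ} and, with a circular construction, to Cai, Jeznach and Tolsa \cite{CJT}. In \cite{DM2} the set is given and the operator is designed for it.

\subsection{Organization of the paper}

Section \ref{Sgeom} contains the Carleson estimate for the Euclidean distance, and Section \ref{Scollect} deduces Theorem \ref{T1}. We compute the effect of one generation of spikes in Section \ref{Sspike}, and prove Theorem \ref{T2} in Section \ref{Ssing}. Theorem \ref{T3} is proved in Section \ref{Sneck}. The proof of Theorem \ref{T4}, in Section \ref{Ssq}, is independent of the other sections.

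We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for $A\lesssim B\lesssim A$.

\section{The $\alpha$-numbers and the regularity of the Euclidean distance}\label{Sgeom}

In this section $\Gamma$ is uniformly rectifiable. Sums over $h$, $s$ or $r$ run over powers of $2$.

\subsection{Flat measures}

A flat measure is a measure $\lambda\H^d_{|P}$, where $\lambda>0$ and $P$ is a $d$-plane. Set
\[
\dist_{x,r}(\mu,\nu)=r^{-d-1}\sup_f\Big|\int f\,d(\mu-\nu)\Big|,\qquad a(x,r)=\inf_{\mu\text{ flat}}\dist_{x,r}(\sigma,\mu),
\]
where $f$ runs over the $1$-Lipschitz functions that vanish outside $B(x,r)$. These are Tolsa's $\alpha$-numbers. Clearly $a\lesssim1$, and $a(y,s)\le(r/s)^{d+1}a(x,r)$ when $B(y,s)\subset B(x,r)$. Tolsa's theorem \cite[Theorem 1.2]{To} says that
\begin{equation}\label{tolsa}
\sum_{s\le R}\int_{B(x,R)}a(y,s)^2d\sigma(y)\lesssim R^d\qquad\text{for }x\in\Gamma,\ R>0 .
\end{equation}

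For $x\in\Gamma$ and $r>0$, choose a flat measure $\mu_{x,r}$ with density $\approx1$, whose plane $P_{x,r}$ meets $\overline B(x,r/4)$, and such that $\dist_{x,r}(\sigma,\mu_{x,r})\lesssim a(x,r)$. If $a(x,r)$ is small, a minimizer will do, as one sees by testing on $(r/4-|\cdot-x|)_+$ and $(r-|\cdot-x|)_+$. Otherwise take any plane through $x$ and density $1$.

The next lemma is standard; compare \cite{To,DFM2,DEM} and, for \eqref{height}, \cite{Do}.

\begin{lemma}\label{Lflat}
For $x\in\Gamma$, $r\in2^\Z$ and $k\ge0$,
\begin{gather}
\dist_{x,2^kr}(\sigma,\mu_{x,r})\lesssim\sum_{j=0}^ka(x,2^jr),\label{up}\\
\dist(y,P_{x,r})\lesssim\sum_{s\le2r}s\,a(y,s)\qquad\text{for }y\in\Gamma\cap B(x,r/8).\label{height}
\end{gather}
\end{lemma}

\begin{proof}
Let $\mu,\mu'$ be flat measures with densities $\lambda,\lambda'\approx1$, whose planes $P,P'$ meet $\overline B(z,\rho/2)$. Set $\kappa=\dist_{z,\rho}(\mu,\mu')$. We claim that
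\begin{equation}\label{twoflat}
\begin{gathered}
\dist(p,P')\lesssim\kappa(\rho+|p-z|)\quad\text{for }p\in P,\\
\dist_{z,R}(\mu,\mu')\lesssim\kappa\quad\text{for }R\ge\rho .
\end{gathered}
\end{equation}
Test on $\dist(\cdot,P')$ times a cut-off. This shows that the average of $\dist(\cdot,P')$ on $P\cap B(z,3\rho/4)$ is $\lesssim\kappa\rho$. As $\dist(\cdot,P')$ is the norm of an affine map, the first estimate follows.

For the second we may assume that $\kappa$ is small. The orthogonal projection from $P$ to $P'$ then has Jacobian $1+O(\kappa)$ and moves points of $B(z,2R)$ by $O(\kappa R)$. Hence $\dist_{z,R}(\H^d_{|P},\H^d_{|P'})\lesssim\kappa$. Taking $R=\rho$ and testing on $(\rho-|\cdot-z|)_+$ gives $|\lambda-\lambda'|\lesssim\kappa$, and the claim follows.

Now $\dist_{x,s}(\mu_{x,s},\mu_{x,2s})\lesssim a(x,2s)$, so \eqref{up} follows from \eqref{twoflat} and the triangle inequality. Similarly $\dist(y,P_{y,2s})\le\dist(y,P_{y,s})+Cs\,a(y,2s)$. Sum this over $s<r$, noting that $\dist(y,P_{y,s})\le s$. Finally apply \eqref{twoflat} to $\mu_{y,r}$ and $\mu_{x,r}$ in $B(y,3r/4)$, where $\kappa\lesssim a(y,2r)$. This gives \eqref{height}.
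\end{proof}

For $W\in\W$, choose $x_W\in\Gamma$ and $r_W=C_n\ell(W)\in2^\Z$ so that $B(x_W,r_W/8)$ contains $W$ and all the points of $\Gamma$ that are nearest to some point of $W$. For a given value of $r_W$, the balls $B(x_W,4r_W)$ have bounded overlap. Set
\[
\mu_W=\mu_{x_W,r_W},\quad P_W=P_{x_W,r_W},\quad\delta_W=\dist(\cdot,P_W),\quad a_W=\sum_{j\ge0}2^{-j}a(x_W,2^jr_W).
\]
Then $(a_W)$ is a Carleson family. Indeed $a_W^2\lesssim\sum_j2^{-j}a(x_W,2^jr_W)^2$, and
\[
\sum_{W\cap B(x,R)\neq\emptyset}a(x_W,2^jr_W)^2r_W^d\lesssim(j+1)R^d,
\]
by \eqref{tolsa} for the cubes with $2^jr_W\le R$ and by $a\lesssim1$ for the $O(j+1)$ other generations.

When $W$ is fixed we write $x$, $r$, $P$ for $x_W$, $r_W$, $P_W$, and $\pi$ for the orthogonal projection on $P$. For $X\in W$ we have $\pi X\in B(x,r/2)$ and $\delta_W(X)\le r/2$. By Fubini's theorem,
\begin{equation}\label{proj}
\fint_Wf(\pi X)\,dX\lesssim r^{-d}\int_{P\cap B(x,r/2)}f\,d\H^d\qquad\text{for }f\ge0 .
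\end{equation}
Testing on $\delta$ times a cut-off gives
\begin{equation}\label{holes}
\int_{P\cap B(x,3r/4)}\delta\,d\H^d\lesssim r^{d+1}a_W .
\end{equation}

\subsection{The Carleson estimate in dimension four}

\begin{proposition}\label{Pgeom}
If $d=4$, the numbers $r_W^{-1}\fint_W|\delta-\delta_W|$ form a Carleson family.
\end{proposition}

\begin{proof}
Fix a ball $B_0$ of radius $R$ centered on $\Gamma$, and consider only the cubes $W$ that meet it. All the radii below are $\lesssim R$, and all the points of $\Gamma$ that we use lie in a fixed multiple $B_1$ of $B_0$.

\smallskip
\noindent{\bf Step 1. Reduction to two cases.}
We have $\delta(X)-\delta_W(X)\le\delta(\pi X)$. By \eqref{proj} and \eqref{holes}, $r^{-1}\fint_W(\delta-\delta_W)_+\lesssim a_W$, which is acceptable.

Now let $X\in W$ satisfy $\delta(X)<\delta_W(X)$, and let $y\in\Gamma$ be nearest to $X$. Then $0<\delta_W(X)-\delta(X)\le\dist(y,P)$. Let $h\le r$ be the power of $2$ with $h\le\dist(y,P)<2h$. By Pythagoras,
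\[
\delta_W(X)^2>|X-y|^2\ge|\pi X-\pi y|^2+\delta_W(X)^2-2\delta_W(X)\dist(y,P).
\]
Therefore
\begin{equation}\label{parab}
\delta_W(X)-\delta(X)<2h\qquad\text{and}\qquad|\pi X-\pi y|^2\le2hr .
\end{equation}
By \eqref{height}, we are in one of the two cases
\[
\text{(a)}\quad h\lesssim\sum_{\sqrt{hr}<s\le2r}s\,a(y,s),\qquad\qquad\text{(b)}\quad h\lesssim\sum_{s\le\sqrt{hr}}s\,a(y,s).
\]
Let $e'_W$ and $e''_W$ be the contributions of these cases to $r^{-1}\fint_W(\delta_W-\delta)_+$.

\smallskip
\noindent{\bf Step 2. Case (a).}
For $p\in P$, let $A_s(p)$ be the supremum of $a(z,s)$ over the points $z\in\Gamma\cap B(x,r/8)$ with $|\pi z-p|\le2s$, and $0$ if there is none. By \eqref{parab}, $h\lesssim\sum_{s\le2r}sA_s(\pi X)$. Since $a(z,s)\lesssim a(z',2s)$ for $z'\in B(z,s)$,
\[
A_s(p)^2\lesssim s^{-4}\int_{\{z'\in B(x,3r):\,|\pi z'-p|\le3s\}}a(z',2s)^2d\sigma(z').
\]
Integrate in $p$, and use \eqref{proj} and Cauchy--Schwarz. We get
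\[
(e'_W)^2r^4\lesssim\sum_{s\le2r}\frac sr\int_PA_s^2\,d\H^4\lesssim\sum_{s\le2r}\frac sr\int_{B(x,3r)}a(z,2s)^2d\sigma(z).
\]
By bounded overlap and \eqref{tolsa}, the sum over $W$ is $\lesssim R^4$.

\smallskip
\noindent{\bf Step 3. Case (b): the spikes.}
Since $a\lesssim1$, the terms of (b) with $s<c_1h$ can be absorbed if $c_1$ is small. Also $\sum_{s\ge c_1h}s(h/s)^2\lesssim h$. Hence there is $s\in[c_1h,\sqrt{hr}]$ such that $a(y,s)\ge c_2(h/s)^2$.

Let $S_{h,s}$ be a maximal $s$-separated subset of $\{z\in\Gamma\cap B_1:a(z,s)\ge c_2(h/s)^2\}$, and let $S_h$ be the union of the $S_{h,s}$ for $c_1h\le s\lesssim R$. These finite sets do not depend on $W$, and $\dist(y,S_h)\le\sqrt{hr}$. The balls $B(z,s/2)$, $z\in S_{h,s}$, are disjoint, and $a(\cdot,2s)\gtrsim(h/s)^2$ on them. Summing a geometric series in $h$, we get
\begin{equation}\label{cost}
\begin{split}
\sum_hh^4\,\#S_h&\lesssim\sum_{s\lesssim R}\sum_h\Big(\frac hs\Big)^4\sigma\big(\{z\in CB_1:a(z,2s)\gtrsim(h/s)^2\}\big)\\
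&\lesssim\sum_{s\lesssim R}\int_{CB_1}a(z,2s)^2d\sigma(z)\lesssim R^4 .
\end{split}
\end{equation}

Choose nested sets $S_h\supset S_h^0\supset S_h^1\supset\cdots$, where $S_h^i$ is a maximal $2^ih$-separated subset of the preceding set. Each point of $S_h$ is within $2^{i+1}h$ of $S_h^i$. Write $r=2^kh$ and $j=\lfloor k/2\rfloor$, so that $2^jh\le\sqrt{hr}\le 2^{j+1}h$, and set
\[
N_h(W)=\#\big(S_h^j\cap B(x,4r)\big),\qquad\vartheta_h=4^{-k}N_h(W).
\]
By Ahlfors regularity, $\vartheta_h\lesssim1$. The point $y$ is within $3\sqrt{hr}$ of $S_h^j\cap B(x,4r)$, so $\pi X$ is within $5\sqrt{hr}$ of the projection of this set. By \eqref{proj}, the proportion of points $X\in W$ that are in case (b) with a given $h$ is $\lesssim N_h(W)(hr)^2r^{-4}=\vartheta_h$. Thus
\[
e''_W\lesssim\sum_{h\le r}(h/r)\,\vartheta_h .
\]
Let $K=\sup_h(h/r)\vartheta_h^{3/4}$. Use $\vartheta_h\lesssim1$ when $h/r\le K$, and $\vartheta_h\le(Kr/h)^{4/3}$ otherwise. This gives $e''_W\lesssim K$, and hence
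\begin{equation}\label{lorentz}
(e''_W)^2r^4\lesssim\sum_{h\le r}h^2r^2\vartheta_h^{3/2}=\sum_{h\le r}h^4\,2^{-k}N_h(W)^{3/2}.
\end{equation}

\smallskip
\noindent{\bf Step 4. Summation over the scales.}
Fix $h$. Let $M_i$, for $j\le i<k$, be the number of points of $S_h^i\sm S_h^{i+1}$ in $B(x,4r)$. Let $M'$ be the number of points of $S_h^k$ in this ball. Then $N_h(W)=M'+\sum_iM_i$, and Ahlfors regularity gives $M'\lesssim1$ and $M_i\lesssim2^{4(k-i)}$. By H\"older's inequality and because $k\le2j+1$,
\[
2^{-k}N_h(W)^{3/2}\lesssim2^{-k}M'+2^{-k}\sum_{i=j}^{k-1}2^{i-j}M_i^{3/2}\lesssim2^{-k}M'+\sum_{i=j}^{k-1}2^{j-i}M_i .
\]
Sum over the cubes with $r_W=2^kh$, using bounded overlap, and then over $k\ge0$. Each $j$ comes from two values of $k$, so the result is at most a constant times
\[
\#S_h+\sum_{i\ge0}\#(S_h^i\sm S_h^{i+1})\sum_{j\le i}2^{j-i}\lesssim\#S_h .
\]
With \eqref{lorentz} and \eqref{cost}, this yields $\sum_W(e''_W)^2r_W^4\lesssim R^4$.
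\end{proof}

\section{Proof of Theorem \ref{T1}}\label{Scollect}

By (E4) it is enough to prove \eqref{CME}, and we may assume that $d=4$. Indeed, if $d<4$, the set $\Gamma\times\R^{4-d}$ is uniformly rectifiable with the same co-dimension. A solution for $\Gamma$ gives a solution for the product that does not depend on the new variables, and \eqref{CME} for the product implies \eqref{CME} for $\Gamma$.

We apply Theorem \ref{T4} with $w=\delta^{1-m}$. For a measure $\mu$, set
\[
I^\mu_\beta(X)=\int\frac{d\mu(y)}{|X-y|^{d+\beta}},\qquad v^\mu=\frac{(I_1^\mu)^2}{I_3^\mu},\qquad H^\mu(X)=c\int\frac{X-y}{|X-y|^n}\,d\mu(y).
\]
If $\mu=\lambda\H^d_{|P}$, then $I^\mu_\beta=c_\beta\lambda\dist(\cdot,P)^{-\beta}$. So $v^\mu$ is a constant times $\lambda\dist(\cdot,P)$. By symmetry and scaling, we can fix $c=c(n,d)$ so that
\begin{equation}\label{flatid}
H^\mu=\dist(\cdot,P)^{1-m}\nabla v^\mu\qquad\text{for all flat }\mu .
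\end{equation}
Take $v=v^\sigma$ and $H=H^\sigma$. The field $H$ is divergence free in $\Omega$. Ahlfors regularity gives $I^\sigma_\beta\approx\delta^{-\beta}$, $v\approx\delta$ and $|\nabla v|+|H|/w\lesssim1$. We claim that
\begin{equation}\label{ptwise}
|\nabla v-w^{-1}H|\lesssim a_W+r_W^{-1}|\delta-\delta_W|\qquad\text{on }W .
\end{equation}

This is trivial unless $a_W$ is small. In that case \eqref{holes} and the Lipschitz bound for $\delta$ give $\delta\lesssim ra_W^{1/(d+1)}$ on $P\cap B(x,r/2)$. So for $X\in W$ we have $\delta_W(X)\ge\delta(X)-\delta(\pi X)\ge\delta(X)/2$, and neither $\sigma$ nor $\mu_W$ charges the ball $B(X,\delta(X)/2)$.

Let $\mathcal K$ be smooth away from $0$ and homogeneous of degree $-d-\beta$, with $\beta\ge1$. Remove the singularity of $\mathcal K(X-\cdot)$ by a cut-off inside $B(X,\delta(X)/2)$. Then split it, with a dyadic partition of unity, into pieces supported in $B(x,2^kr)$, $k\ge0$, with Lipschitz constants $\lesssim(2^kr)^{-d-\beta-1}$. By \eqref{up},
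\[
\Big|\int\mathcal K(X-y)\,d(\sigma-\mu_W)(y)\Big|\lesssim\sum_{k\ge0}(2^kr)^{-\beta}\sum_{j\le k}a(x,2^jr)\lesssim r^{-\beta}a_W .
\]
This applies to $I_1$, $I_3$, their gradients, and $H$ (for which $\beta=m-1$). It gives
\[
|\nabla v-\nabla v^{\mu_W}|+r^{m-1}|H-H^{\mu_W}|\lesssim a_W\qquad\text{on }W .
\]
Now \eqref{ptwise} follows from \eqref{flatid}. By Proposition \ref{Pgeom}, the averages of the right-hand side of \eqref{ptwise} form a Carleson family. Theorem \ref{T4} applies, and Theorem \ref{T1} follows. \qed

\section{A periodic field of spikes}\label{Sspike}

In this section and the next, $d\ge5$, the operator is $L_\infty$, and ``periodic'' means $\Z^d$-periodic. Let $\vp:\R^d\to\R^m$ be Lipschitz, with graph $\Gamma_\vp$, and let $g$ be bounded and continuous on $\R^d$. We denote by $u_{\vp,g}$ the unique bounded solution in $\R^n\sm\Gamma_\vp$ with boundary value $g(x)$ at $(x,\vp(x))$.

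\subsection{The cell problem}

Fix $M\ge1$. Let $A:\R^d\to\R^m$ be linear, with $\|A\|\le M$, and let $P$ be its graph. Write points as $X=p+t$, with $p\in P$ and $t\perp P$, and set $r=|t|$. Let $\psi$ be periodic, with $|\psi|\le1$ and $|\nabla\psi|\le1$.

\begin{lemma}\label{Lcell}
There is a probability measure $\nu_A$ on $\R^d/\Z^d$ such that, for $g$ continuous and periodic,
\[
\Big|u_{A+\psi,g}(X)-\int g\,d\nu_A\Big|\le C\|g\|_\infty\,r^{-\theta}\qquad\text{when }r\ge2 .
\]
Here $C$ and $\theta>0$ depend only on $n$, $d$ and $M$.
\end{lemma}

\begin{proof}
By uniqueness, $u=u_{A+\psi,g}$ is invariant under the lattice $\{(k,Ak):k\in\Z^d\}$. Let $R\ge2$. Modulo the lattice, $\{r=2R\}$ is connected, because $m\ge2$, and it is covered by a bounded number of balls of radius $R/4$. Apply Harnack's inequality there to $u-\inf_{r\ge R}u$, and then the maximum principle in $\{r>2R\}$. We find that the oscillation of $u$ on $\{r\ge2R\}$ is at most $1-c$ times its oscillation on $\{r\ge R\}$. So $u$ has a limit at infinity, with the stated rate. This limit is a positive linear functional of $g$, equal to $1$ when $g=1$.
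\end{proof}

\subsection{The effect of one generation}

Fix $\eta\in(0,1/3]$ and a unit vector $\ee\in\R^m$. Let $\zeta:\R\to[0,1]$ be smooth, supported in $(-1,1)$, equal to $1$ near $0$, with $|\zeta'|\le2$. Let $q$ be a large integer and $h=q^{-2}$. Set
\begin{equation}\label{psi}
\begin{gathered}
\Sigma=\{y\in q^{-1}\Z^d:\cos2\pi y_1\ge1/2\},\\
\psi(x)=h\sum_{y\in\Sigma}\zeta\Big(\frac{\eta|x-y|}{2h}\Big)\ee .
\end{gathered}
\end{equation}
There are about $h^{-d/2}$ terms in each period. For $h$ small their supports are disjoint, so $|\psi|\le h$ and $|\nabla\psi|\le\eta$.

\begin{proposition}\label{Pspike}
There are $c_0,h_0>0$, depending only on $n$, $d$, $M$ and $\eta$, such that for $h\le h_0$ and $\|A\|\le M$,
\[
\int\cos(2\pi x_1)\,d\nu_A(x)\ge c_0h .
\]
\end{proposition}

\begin{proof}
Constants may depend on $n$, $d$, $M$ and $\eta$. Let $\Gamma$ be the graph of $A+\psi$, and set $p_y=(y,Ay)$ and $\varrho(p)=\min_{y\in\Sigma}|p-p_y|$. Let $\T$ be the quotient of $P$ by the lattice. All integrals are taken on $\T\times P^\perp$, with the measure $d\mathfrak m=r^{1-m}dX$. In polar coordinates in $t$, this is the product of $dp$, $dr$ and the surface measure of $S^{m-1}$.

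\smallskip
\noindent{\bf Step 1. Flattening.}
For $(x,x')\in\R^d\times\R^m$, set
\[
\Theta(x,x')=\Big(x,\ x'+\zeta\Big(\frac{\eta|x'-Ax|}{2h}\Big)\psi(x)\Big).
\]
For each $x$, the added term is $\eta$-Lipschitz in $x'$. So $\Theta$ is a bi-Lipschitz diffeomorphism, with bounds independent of $h$. It commutes with the lattice, maps $P$ onto $\Gamma$, and is the identity outside $Z=\bigcup_y\overline B(p_y,C_1h)$.

Let $u=u_{A+\psi,g}\circ\Theta$, with $g(x)=\cos2\pi x_1$. Then $\diver(r^{1-m}\A\nabla u)=0$ outside $P$, where $\A$ is a bounded uniformly elliptic matrix, and
\[
\A=(r/\delta)^{m-1}I\qquad\text{outside }Z .
\]
We have $|\delta-r|\le h$ everywhere. If $p\notin Z$, then $p\in\Gamma$, and so $\delta\le r$. If $\varrho(p)>C_1h+\sqrt{2hr}$, then $\delta=r$, because the squared distance from $X$ to any point of $\Gamma\cap Z$ is at least $(\varrho(p)-C_1h)^2+r^2-2hr$. Consequently
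\begin{equation}\label{AI}
|\A-I|\lesssim\min(1,h/r)\,\mathbf 1_{\{\varrho(p)\le C_1h+\sqrt{2hr}\}} .
\end{equation}
For a given $r$, this set of points $p\in\T$ has measure $\lesssim\min(1,(h+r)^{d/2})$. Hence
\begin{equation}\label{L2}
\int|\A-I|^2\dm\lesssim h^{1+d/2}+h^2\int_h^1r^{d/2-2}dr+h^2\int_1^\infty\frac{dr}{r^2}\lesssim h^2 .
\end{equation}

\smallskip
\noindent{\bf Step 2. Comparison with the flat solution.}
Let $\xi\in P$ satisfy $\xi\cdot p=2\pi p_1$ for $p\in P$; then $|\xi|\approx1$. The function $u_0=e^{-|\xi|r}\cos(\xi\cdot p)$ solves $\diver(r^{1-m}\nabla u_0)=0$ and equals $u$ on $P$. So $z=u-u_0$ is bounded, tends to $0$ uniformly as $r\to0$, and satisfies
\[
\diver(r^{1-m}\A\nabla z)=-\diver\big(r^{1-m}(\A-I)\nabla u_0\big).
\]
Let $\phi_R$ be a cut-off in $r$, equal to $1$ for $r\le R$ and to $0$ for $r\ge2R$, with $|\nabla\phi_R|\lesssim1/R$. Then $\int|\nabla\phi_R|^2\dm\lesssim1/R$. For $\lambda>0$, the functions $(\pm z-\lambda)_+\phi_R^2$ have compact support away from $P$. Use them as test functions, and let $\lambda\to0$ and $R\to\infty$. By \eqref{L2},
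\begin{equation}\label{energy}
\int|\nabla z|^2\dm\lesssim\int|\A-I|^2\dm\lesssim h^2 .
\end{equation}

Set $u_\infty=\int g\,d\nu_A$. Lemma \ref{Lcell} and the interior gradient estimate give $|\nabla u|\lesssim r^{-1-\theta}$ for large $r$. Thus $\nabla u\in L^1(\mathfrak m)$. Testing the equation for $u$ with $(r-\lambda)_+\phi_R$ and passing to the limit, we get $\int\A\nabla u\cdot\nabla r\dm=0$. On the other hand, $\cos(\xi\cdot p)$ has mean zero on $\T$, so integration along rays gives $\int\nabla u\cdot\nabla r\dm=|\T|\,|S^{m-1}|\,u_\infty$. By \eqref{L2} and \eqref{energy},
\begin{equation}\label{first}
|\T|\,|S^{m-1}|\,u_\infty=\int(I-\A)\nabla u\cdot\nabla r\dm=\int(I-\A)\nabla u_0\cdot\nabla r\dm+O(h^2).
\end{equation}

\smallskip
\noindent{\bf Step 3. The sign of the main term.}
The last integrand is $O(e^{-|\xi|r})$. So the points with $p\in Z$ contribute $O(h^{d/2})$. When $p\notin Z$, the integrand is
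\[
|\xi|\big((r/\delta)^{m-1}-1\big)e^{-|\xi|r}\cos(\xi\cdot p),\qquad\text{with }\delta\le r .
\]
It can be negative only if $\cos(\xi\cdot p)<0$. Then $\varrho(p)\ge1/12$, and \eqref{AI} forces $r\gtrsim1/h$. These points contribute $O(e^{-c/h})$.

Set $\bar\ee=(0,\ee)$. Its component orthogonal to $P$ has length at least $2c_1$, where $c_1=\frac12(1+M^2)^{-1/2}$. Consider the points $X=p+t$ such that
\[
1\le r\le2,\qquad t\cdot\bar\ee\ge c_1,\qquad p\notin Z,\qquad|p-p_y|^2\le c_1h/2\ \text{ for some }y\in\Sigma .
\]
For $h$ small they form a set of measure $\gtrsim1$, on which $\cos(\xi\cdot p)\ge1/4$. The tip $p_y+h\bar\ee$ belongs to $\Gamma$, so
\[
\delta(X)^2\le|p-p_y|^2+r^2-2h\,t\cdot\bar\ee+O(h^{3/2})\le r^2-c_1h .
\]
The integrand is therefore $\gtrsim h$ on this set. Now \eqref{first} gives $u_\infty\ge ch-Ch^2$.
\end{proof}

\section{Singular harmonic measure on $C^1$ graphs}\label{Ssing}

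\subsection{Two limiting arguments}

\begin{lemma}\label{Lstab}
Suppose that $\vp_j\to\vp$ and $g_j\to g$ locally uniformly, with the $\vp_j$ uniformly Lipschitz and the $g_j$ continuous and uniformly bounded. Then $u_{\vp_j,g_j}\to u_{\vp,g}$ locally uniformly in $\R^n$.
\end{lemma}

\begin{proof}
By \eqref{holder} and the interior H\"older estimate, the solutions are locally equicontinuous in $\R^n$. The weights converge locally uniformly outside $\Gamma_\vp$. By Caccioppoli's inequality, any subsequential limit is a bounded solution for $\Gamma_\vp$. It has boundary values $g$, so it is $u_{\vp,g}$.
\end{proof}

For $\vp\in\X$, let $\omega_\vp$ be the projection on $\R^d$ of the harmonic measure of $\Gamma_\vp$ with pole $X_\vp=(0,\vp(0)+\ee)$. By Lemma \ref{Lstab}, $\int f\,d\omega_\vp$ depends continuously on $\vp$ when $f$ is bounded and continuous.

The next lemma is a blow-up argument of the kind used in periodic homogenization. We keep $\psi$ and $\nu_A$ from Section \ref{Sspike}.

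\begin{lemma}\label{Ltwo}
Let $g\ge0$ be continuous and periodic, with $\int g\,d\nu_A\le\Lambda$ whenever $\|A\|\le M$. Let $\vp\in\X$ satisfy $\|\nabla\vp\|_\infty\le M$. Let $F\ge0$ be continuous and periodic, and let $\chi$ be smooth and periodic, with $\chi=1$ on $\{F>0\}$. For $N\in\mathbb N$, set $\vp^N(x)=\vp(x)+N^{-1}\chi(x)\psi(Nx)$. Then
\[
\limsup_{N\to\infty}\int F(x)g(Nx)\,d\omega_{\vp^N}(x)\le\Lambda\int F\,d\omega_\vp .
\]
\end{lemma}

\begin{proof}
Let $U_N$ be the solution for $\Gamma_{\vp^N}$ with data $F(x)(g(Nx)-\Lambda)$, and let $\delta_N$ be the distance to this graph. Fix $T\ge3$, and take any points $X_N$ with $\delta_N(X_N)=T/N$. By periodicity we may assume that they are bounded. Pick $x_N\in N^{-1}\Z^d$ within $\sqrt d/N$ of the projection of $X_N$ on $\R^d$. Along a subsequence, $x_N\to x$.

Translate by $-(x_N,\vp(x_N))$ and dilate by $N$. The graphs converge to the graph of $A+\chi(x)\psi$, where $A=\nabla\vp(x)$. The data converge to $F(x)(g-\Lambda)$. Along a further subsequence, the points $X_N$ converge to a point $Y$ at distance $T$ from the limit graph. By Lemma \ref{Lstab},
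\[
U_N(X_N)\to F(x)\big(u_{A+\chi(x)\psi,\,g}(Y)-\Lambda\big).
\]
Either $F(x)=0$, or $\chi(x)=1$ and Lemma \ref{Lcell} applies. In both cases the limit is at most $CT^{-\theta}$, with $C$ independent of $T$.

The maximum principle in $\{\delta_N>T/N\}$ now gives $\limsup U_N(X_{\vp^N})\le CT^{-\theta}$. Let $T\to\infty$, and recall that $\int F\,d\omega_{\vp^N}\to\int F\,d\omega_\vp$ by Lemma \ref{Lstab}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Let $\mathcal U_j$ be the set of $\vp\in\X$ for which there is a continuous periodic function $f\ge0$ with
\begin{equation}\label{Uj}
\int f\,d\omega_\vp<2^{-j}\qquad\text{and}\qquad|\{x\in[0,1]^d:f(x)<1\}|<2^{-j}.
\end{equation}
This set is open. Suppose that $\vp\in\bigcap_j\mathcal U_j$, with functions $f_j$. Then $\sum_jf_j$ is finite $\omega_\vp$-almost everywhere. By Borel--Cantelli it is infinite Lebesgue-almost everywhere. So $\omega_\vp$ is singular, and by Harnack's inequality the same is true for every pole. By Baire's theorem, it remains to show that each $\mathcal U_j$ is dense.

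Let $\vp_0\in\X$ and $\eta\in(0,1/3]$ be given, and set $M=\|\nabla\vp_0\|_\infty+1$. We shall choose $K\ge1$ large and then $h$ small. Take $\psi$ as in \eqref{psi}, and set $\eps=c_0h/2$. Choose smooth periodic functions $\chi,\wt\chi$ with values in $[0,1]$ such that
\begin{itemize}
\item $\chi=0$ on the support of $\psi$, and $\chi=1$ on $\{\wt\chi>0\}$;
\item $\wt\chi=1$ outside the balls $B(y,6h/\eta)$, $y\in\Sigma$.
\end{itemize}
Set $g(x)=\wt\chi(x)\exp(-\eps\cos2\pi x_1)$. Since $e^{-s}\le1-s+s^2$ for $|s|\le1$, Proposition \ref{Pspike} gives
\[
\int g\,d\nu_A\le1-\eps c_0h+\eps^2=1-\eps^2\qquad\text{for }\|A\|\le M .
\]

Let $J=\lceil K\eps^{-2}\rceil$. We choose integers $N_1<\dots<N_J$ one after the other, and set
\[
\begin{gathered}
\chi_k(x)=\prod_{i<k}\chi(N_ix),\qquad F_k(x)=\prod_{i\le k}g(N_ix),\\
\vp_k(x)=\vp_{k-1}(x)+N_k^{-1}\chi_k(x)\psi(N_kx).
\end{gathered}
\]
If $N_k$ is large enough, $|\nabla(\vp_k-\vp_{k-1})|\le2\eta$. On the support of $\psi(N_k\cdot)$, the nonnegative functions $\chi_l$, $l>k$, vanish, and so do their gradients. Hence at each point at most one of the increments has a nonzero value or gradient. It follows that
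\[
|\vp_k-\vp_0|\le h,\qquad|\nabla(\vp_k-\vp_0)|\le2\eta,\qquad\|\nabla\vp_k\|_\infty\le M .
\]
We also have $\chi_k=1$ on $\{F_{k-1}>0\}$. By Lemma \ref{Ltwo} and induction, we can take $N_k$ so large that $\int F_k\,d\omega_{\vp_k}\le(1-\eps^2/2)^k$. Thus $f=e^{K/4}F_J$ satisfies
\[
\int f\,d\omega_{\vp_J}\le e^{-K/4}.
\]

Now consider the Lebesgue measure on $[0,1]^d$. The set where $\wt\chi(N_ix)\ne1$ for some $i$ has measure at most $CJh^{d/2}\le CKh^{d/2-2}$, where $C$ does not depend on $K$ or $h$. Outside this set,
\[
\log f(x)=\frac K4-\eps\sum_{i\le J}\cos(2\pi N_ix_1).
\]
By orthogonality, the last term has squared $L^2$ norm $\eps^2J/2\le K$. Chebyshev's inequality gives
\[
|\{x\in[0,1]^d:f(x)<1\}|\le CKh^{d/2-2}+16/K .
\]
Since $d\ge5$, we get \eqref{Uj} for $\vp_J$ by taking $K$ large and then $h\le\eta$ small. As $\eta$ was arbitrary, $\mathcal U_j$ is dense. \qed

\section{A necklace with absolutely continuous harmonic measure}\label{Sneck}

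We first construct a one-dimensional set $\Gamma\subset\R^3\subset\R^{m+1}$. The set of Theorem \ref{T3} will be $\R^{d-1}\times\Gamma\subset\R^n$. Rotations of $\R^3$ are extended by the identity on the other coordinates.

\subsection{Construction of the set}

Let $N_k\ge2^{k+10}$, $k\ge1$, be integers. Set $\rho_0=1$ and $\rho_k=\rho_{k-1}/N_k$. The circles of generation $0$ are $\{2\pi i\}\times S^1\subset\R\times\R^2$, $i\in\Z$, with marked points $(2\pi i,1,0)$. We call their union $\Gamma^*$.

A circle $\gamma$ of generation $k$ has radius $\rho_k$, and we give it $N_{k+1}$ children of radius $\rho_{k+1}$. Their centers are equally spaced on $\gamma$, and one of the centers is the marked point. Each child lies in the plane of $\R^3$ that is normal to $\gamma$ at its center. We mark on each child the point farthest from the center of $\gamma$.

Let $E_\gamma$ be the Hausdorff limit of the successive generations of descendants of $\gamma$, and let $\Gamma$ be the union of the $E_\gamma$ of generation $0$. Let $\sigma$ be the measure on $\Gamma$ with $\sigma(E_\gamma)=2\pi\rho_k$ for every $\gamma$ of generation $k$. Set
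\[
U_\gamma=\{X\in\R^{m+1}:\dist(X,\gamma)<2^{-k}\rho_k\}.
\]
The following facts are immediate from the construction.
\begin{enumerate}
\item The Hausdorff distance from $\gamma$ to $E_\gamma$ is at most $5\rho_{k+1}$. Distinct circles of generation $k$ are at distance at least $6\rho_k$.
\item The tubes $U_\gamma$ of one generation are disjoint, and each contains the tubes of its children. On $U_\gamma$ we have $\delta=\dist(\cdot,E_\gamma)\le2^{1-k}\rho_k$ and $\dist(\cdot,\Gamma\sm E_\gamma)\ge4\rho_k$.
\item All the $E_\gamma$ of one generation are congruent. The rotation $T_\gamma$ of angle $2\pi/N_{k+1}$ about the axis of $\gamma$ permutes the children cyclically, and permutes the descendants of each generation. It preserves $U_\gamma$ and $\sigma_{|E_\gamma}$.
\end{enumerate}

If $x\in\Gamma$ and $10\rho_k\le r<10\rho_{k-1}$, with $\rho_{-1}=\infty$, then $B(x,r)$ meets $\lesssim r/\rho_k$ and contains $\gtrsim r/\rho_k$ of the sets $E_\gamma$ of generation $k$. So $\sigma$ is Ahlfors regular, with constants that do not depend on the $N_k$. By (3), $\H^1$ gives equal masses to the $E_\gamma$ of one generation, and hence $\H^1_{|\Gamma}$ is a constant multiple of $\sigma$. In the same way, $\H^d$ on $\R^{d-1}\times\Gamma$ is a constant multiple of $dz\,d\sigma$.

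The set $\R^{d-1}\times\Gamma$ is purely unrectifiable. Otherwise it would have an approximate tangent $d$-plane at some point, and by Ahlfors regularity this would be a true tangent plane. This is impossible by (1): near each point, and at each scale $\rho_k$, the set approximates the product of $\R^{d-1}$ with a circle of radius $\rho_k$.

\subsection{A symmetric weight}

Let $w=D_\alpha^{1-m}$ be the weight of $L_\alpha$ for $\Gamma$ and $\sigma$. If $\alpha=\infty$, set $\wt w=w$. If $\alpha<\infty$, set $\wt w(X)=w(X)$ when $X\in\Omega$ lies in no tube, and otherwise
\[
\wt w(X)=\Big(\int_{E_\gamma}|X-y|^{-1-\alpha}d\sigma(y)\Big)^{(m-1)/\alpha},
\]
where $U_\gamma$ is the smallest tube that contains $X$. By (2) and (3), in all cases,
\begin{equation}\label{sym}
\wt w\circ T_\gamma=\wt w\quad\text{on }U_\gamma,\ \text{ for every }\gamma .
\end{equation}
On $U_\gamma$, the integral over $E_\gamma$ is $\approx\delta^{-\alpha}$, and the integral over $\Gamma\sm E_\gamma$ is $\lesssim\rho_k^{-\alpha}$. Hence $\wt w\approx\delta^{1-m}$, and for $\alpha<\infty$,
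\begin{equation}\label{pert}
\Big|\frac{\wt w}w-1\Big|\lesssim\sum_{k\ge0:\ \delta\le2^{1-k}\rho_k}(\delta/\rho_k)^\alpha .
\end{equation}
Let $G$ and $\omega^\infty$ be given by (E3) for the weight $\wt w$.

\begin{lemma}\label{Lsym}
For each $k\ge0$ there is an integer $M_k$ with the following property. Suppose that $N_{k+1}\ge M_k$ and, if $k\ge1$, that $N_k\ge M_k$. Let $\alpha\in[\frac1{k+1},k+1]\cup\{\infty\}$. Then for each $\gamma$ of generation $k$ and each rotation $T$ about its axis,
\[
G\circ T\le(1+2^{-k})\,G\qquad\text{on }\partial U_\gamma .
\]
The number $M_k$ does not depend on the other $N_i$.
\end{lemma}

\begin{proof}
Fix $k$, and suppose that there is a sequence of counterexamples, indexed by $j$, for which $N_{k+1}$ and (if $k\ge1$) $N_k$ tend to infinity. We may assume that the exponents are all infinite or converge to a finite $\alpha>0$. After a similarity, $\gamma=\{0\}\times S^1$.

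If $k\ge1$, the parent of $\gamma$ is now a circle of radius $N_k$, tangent to the first axis at the origin. Its tube has radius $2^{1-k}N_k$, so it eventually contains any given point. The children of other parents move off to infinity. Thus, for every $k\geq 0$, the circles of generation $k$ converge locally to those of $\Gamma^*$. Since $N_{k+1}\to\infty$, the sets $\Gamma_j$ and the tubes of generation $k+1$ converge locally to $\Gamma^*$. The rescaled measures $\sigma_j$ converge weakly to length on $\Gamma^*$.

It follows that $\wt w_j$ converges almost everywhere to a weight $w^*$. If $\alpha=\infty$, then $w^*=\dist(\cdot,\Gamma^*)^{1-m}$. If $\alpha<\infty$, then $w^*(X)$ is given by the integral over one circle of $\Gamma^*$ when $X$ is within $2^{-k}$ of that circle, and by the integral over all of $\Gamma^*$ otherwise. Here Ahlfors regularity controls the tails of the integrals. In both cases $w^*$ is invariant under all rotations $T$ about the first axis.

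Normalize $G_j(0)=1$. The constants in (E1) and \eqref{green} are uniform in $j$. So a subsequence of $(G_j)$ converges locally uniformly to a positive solution $G^*$ for $w^*$, which vanishes continuously on $\Gamma^*$. By uniqueness, $G^*\circ T$ is a multiple of $G^*$, and the factor is $1$ because $T$ fixes the origin. Hence $G_j\circ T/G_j\to1$ on the compact set $\partial U_\gamma$, uniformly in $T$. This is a contradiction.
\end{proof}

From now on we take $N_k=\max(M_{k-1},M_k,2^{k+10})$. This choice does not depend on $\alpha$.

\begin{lemma}\label{LG}
For every $\alpha\in(0,\infty]$, we have $G\approx\delta$ in $\Omega$.
\end{lemma}

\begin{proof}
Let $\gamma$ be of generation $k$, and let $T$ be a power of $T_\gamma$. Then $G\circ T\le\kappa_kG$ on $\partial U_\gamma$. Here $\kappa_k=1+2^{-k}$ for all large $k$, by Lemma \ref{Lsym}. For the finitely many other $k$, Harnack's inequality gives a finite constant $\kappa_k$. So $\prod_k\kappa_k<\infty$.

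By \eqref{sym}, $f=\kappa_kG-G\circ T$ is a solution in $U_\gamma\sm\Gamma$. It vanishes on $E_\gamma$, so $f\ge0$ in $U_\gamma$ by the maximum principle. Let $\gamma'$ be a child of $\gamma$, and take $\phi\in C_c^\infty(U_{\gamma'})$, with $\phi\ge0$ and $\phi=1$ near $E_{\gamma'}$. Test the equation for $f$ with $\phi\min(1,(f/\lambda-1)_+)$. The term where the derivative falls on the second factor is nonnegative. Letting $\lambda\to0$, we obtain
\[
0\le-\int\wt w\nabla f\cdot\nabla\phi=\kappa_k\,\omega^\infty(E_{\gamma'})-\omega^\infty(TE_{\gamma'}).
\]
Thus the masses of any two children of $\gamma$ differ by a factor at most $\kappa_k$, and
\begin{equation}\label{mass}
\kappa_k^{-1}\le\frac{N_{k+1}\,\omega^\infty(E_{\gamma'})}{\omega^\infty(E_\gamma)}\le\kappa_k .
\end{equation}

The translation $S$ by $2\pi$ along the first axis preserves $\Gamma$ and $\wt w$. So $G\circ S=cG$ for some $c>0$. By (E1), $c^i=G(S^i0)/G(0)$ grows at most polynomially as $i\to\pm\infty$, and hence $c=1$. The sets $E_\gamma$ of generation $0$ therefore have the same mass.

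With \eqref{mass}, this gives $\omega^\infty(E_\gamma)\approx\sigma(E_\gamma)$ for all $\gamma$, and so $\omega^\infty\approx\sigma$. Now \eqref{green}, with $d=1$, says that $G(A_{x,r})\approx r$. The lemma follows by Harnack's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Consider $\R^{d-1}\times\Gamma\subset\R^n$, and regard $w$, $\wt w$ and $G$ as functions on $\R^n$ that do not depend on the first $d-1$ variables. Integrating out these variables, we see that $w$ is a constant multiple of the weight of $L_\alpha$ for the product and its Hausdorff measure.

We apply Theorem \ref{T4} with $v=G$ and $H=\wt w\nabla G$. This field is divergence free. By Lemma \ref{LG} and Caccioppoli's inequality, $v\approx\delta$ and $\fint_W|\nabla v|\lesssim1$. If $\alpha=\infty$, then $e_W=0$. Otherwise \eqref{pert} gives $e_W\lesssim\eps(\ell(W))$, where
\[
\eps(\ell)=\sum_{k\ge0:\ \ell\le C2^{-k}\rho_k}(\ell/\rho_k)^\alpha,\qquad\sum_{\ell\in2^\Z}\eps(\ell)\lesssim\sum_{k\ge0}2^{-k\alpha}<\infty .
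\]
The cubes of sidelength $\ell$ that meet $B(x,R)$ contribute $\lesssim\eps(\ell)^2R^d$ to the Carleson sum. So $(e_W)$ is a Carleson family, and the harmonic measure of $L_\alpha$ is $A^\infty$. \qed

\section{Square function estimates}\label{Ssq}

We prove Theorem \ref{T4}. By (E4), only \eqref{CME} needs a proof. Let $u$ be a solution with $|u|\le1$. Since $\log w$ is $C/\ell(W)$-Lipschitz on $4W$, the interior Schauder and Caccioppoli estimates give
\begin{equation}\label{schauder}
\sup_W|\nabla u|\lesssim\Big(\fint_{2W}|\nabla u|^2\Big)^{1/2}\lesssim\ell(W)^{-1}.
\end{equation}

Fix $x\in\Gamma$ and $0<\eps<R$, and set
\[
\phi(X)=\min\big(1,(2-|X-x|/R)_+\big)\,\min\big(1,(\delta(X)/\eps-1)_+\big).
\]
This function has compact support in $\Omega$. Let $b_W=\|\nabla\phi\|_{L^\infty(2W)}$. Then $b_W\lesssim R^{-1}$, except when $\ell(W)\approx\eps$, where $b_W\lesssim\eps^{-1}$. Also $b_W=0$ unless $W$ meets $B(x,CR)$. Counting the cubes of each size, we get
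\begin{equation}\label{bW}
\sum_Wb_W\,\ell(W)^{d+1}\lesssim R^d .
\end{equation}

Set $J=\int wv\phi^2|\nabla u|^2$. This integral is finite, and comparable to $\int\delta^{2-m}\phi^2|\nabla u|^2$. Testing the equation with $uv\phi^2$ gives $J=J_1+J_2+J_3$, where
\[
\begin{gathered}
J_1=-2\int wuv\phi\,\nabla u\cdot\nabla\phi,\qquad J_2=-\int u\phi^2\,\nabla u\cdot H,\\
J_3=-\int wu\phi^2\,\nabla u\cdot(\nabla v-w^{-1}H).
\end{gathered}
\]
Note that $\int_Ww\approx\ell(W)^{d+1}$, and that $v|\nabla u|\lesssim1$ by \eqref{schauder}. So $|J_1|\lesssim R^d$ by \eqref{bW}.

Since $H$ is divergence free, $J_2=\int u^2\phi\,\nabla\phi\cdot H$. The assumptions imply that $\int_W|H|\lesssim\ell(W)^{d+1}$. Hence $|J_2|\lesssim R^d$ as well.

For $J_3$, observe that $\sup_W\phi\le\inf_{2W}\phi+C\ell(W)b_W$. By \eqref{schauder},
\[
\sup_W\phi|\nabla u|\lesssim\Big(\fint_{2W}\phi^2|\nabla u|^2\Big)^{1/2}+b_W .
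\]
We sum over the cubes that meet $B(x,2R)$. By Cauchy--Schwarz, the boundedness of $(e_W)$, \eqref{bW}, and the bounded overlap of the cubes $2W$,
\[
\begin{split}
|J_3|&\lesssim\sum_We_W\,\ell(W)^{d+1}\Big[\Big(\fint_{2W}\phi^2|\nabla u|^2\Big)^{1/2}+b_W\Big]\\
&\lesssim\Big(\sum_We_W^2\ell(W)^d\Big)^{1/2}\Big(\sum_W\ell(W)^{2-m}\int_{2W}\phi^2|\nabla u|^2\Big)^{1/2}+R^d\\
&\lesssim R^{d/2}J^{1/2}+R^d .
\end{split}
\]
Thus $J\lesssim R^d$, uniformly in $\eps$. Letting $\eps\to0$ gives \eqref{CME}. \qed

\end{document}
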